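\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\hO}{\widehat\Omega}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks[4]

\begin{document}
\title[Complete K\"ahler domains and pluripolar sets]{Complete K\"ahler domains are pseudoconvex up to pluripolar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32Q15, 32E40, 32D20, 32U30, 32U40}
\keywords{Complete K\"ahler domains, pluripolar sets, removable singularities, plurisubharmonic functions, closed positive currents}

\begin{abstract}
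We prove that a domain which carries a complete K\"ahler metric is a locally Stein domain with a closed pluripolar set removed, and that the metric and all plurisubharmonic functions extend across this set. Nothing is assumed about the boundary or the curvature. As a consequence, we characterize the complete K\"ahler domains in Stein manifolds.
\end{abstract}
\maketitle

\section{Introduction}

Every Stein manifold carries a complete K\"ahler metric. In 1956 Grauert \cite{Grauert} studied to what extent the converse holds. He showed that a complete K\"ahler domain with real-analytic boundary is pseudoconvex. He also showed that some hypothesis is needed, because the complement of any subvariety of a Stein manifold is complete K\"ahler. Ohsawa \cite{OhsawaC1} weakened the boundary regularity to $C^1$, and Diederich--Pflug \cite{DP} replaced it by the condition that the domain be the interior of its closure; see \cite{LZ} for a recent generalization. These hypotheses exclude the thin parts of the boundary, where the converse actually fails. Such parts can be far from analytic, since any closed complete pluripolar set may be removed from a Stein manifold (see \cite[Theorem 3.1]{Wang22}).

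In this paper we treat arbitrary domains. For a domain $\Omega$ in a complex manifold $X$, let $\hO$ be the interior of the intersection of all locally Stein open subsets of $X$ containing $\Omega$. This is the smallest locally Stein open set containing $\Omega$, and it is Stein if $X$ is \cite{DG}. Pluripolar will always mean locally pluripolar.

\begin{theorem}\label{thm:main}
Let $\Omega$ be a domain in a complex manifold, and let $\omega$ be a complete K\"ahler metric on $\Omega$. Then $\hO\setminus\Omega$ is pluripolar. Moreover, $\omega$ has locally finite mass in $\hO$, and its extension by zero is a closed positive current on $\hO$.
\end{theorem}

In particular, if $X$ is Stein and no nonempty relatively open subset of $\partial\Omega$ is pluripolar, then $\Omega$ is complete K\"ahler if and only if it is Stein. The local pseudoconvexity of $\Omega$ under the hypotheses of Grauert, Ohsawa and Diederich--Pflug also follows, since $\Omega$ is dense in $\hO$. At the other extreme, let $K$ be a compact subset of a domain $D$ in a Stein manifold of dimension at least two. By Hartogs' theorem we obtain: \emph{if $D\setminus K$ is connected and complete K\"ahler, then $K$ is pluripolar}.

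Earlier results on thin complements assume regularity of the set or control of the metric. Ohsawa \cite{OhsawaAn} proved that a $C^1$ submanifold of real codimension two with complete K\"ahler complement is complex. Diederich--Forn\ae ss \cite{DF} proved the same for real-analytic sets of higher codimension, and gave smooth counterexamples. Anchouche \cite{Anchouche} treated compact sets under curvature and volume conditions. X.~Liu \cite{Liu} studied complete metrics which are \emph{assumed} to have local plurisubharmonic (psh) potentials across the complement. He pointed out that the extension of the K\"ahler form is the obstacle to dropping this assumption, and raised the problem of finding a class of sets that contains the complements of complete K\"ahler domains. Theorem \ref{thm:main} provides both the extension and the class.

Our second result concerns removable singularities.

\begin{theorem}\label{thm:psh}
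Let $\Omega$ be a complete K\"ahler domain in a complex manifold. Then each psh function on $\Omega$ is the restriction of exactly one psh function on $\hO$.
\end{theorem}

Applying this to $|f|$, we see that holomorphic functions $f$ extend as well. Thus a complete K\"ahler domain in a Stein manifold has the single-sheeted envelope of holomorphy $\hO$. For complements of complete pluripolar sets, extension theorems of this kind are due to Chen--Wu--Wang \cite{CWW} and Wang \cite{Wang22,Wang23}. Once Theorem \ref{thm:main} is known, their method gives Theorem \ref{thm:psh}.

It remains to decide which pluripolar sets occur. By a \emph{test current} on a complex manifold $Y$ we mean a compactly supported positive current $T$ of bidimension $(1,1)$ such that $\partial\db T$ has order zero. We call an open set $\Omega\subset Y$ \emph{$T$-parabolic} if, for every compact set $L\subset\Omega$,
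$$
\inf\Big\{\int\ii\partial\chi\wedge\db\chi\wedge T:\ \chi\in C_c^\infty(\Omega,[0,1]),\ \chi=1\text{ on }L\Big\}=0.
$$

\begin{theorem}\label{thm:char}
For a domain $\Omega$ in a Stein manifold, the following are equivalent.
\begin{enumerate}
\item[(a)] $\Omega$ carries a complete K\"ahler metric.
\item[(b)] $\Omega$ is $T$-parabolic for every test current $T$ on $\hO$.
\item[(c)] There is a continuous psh function $\psi$ on $\hO$, smooth on $\Omega$, such that $\ii\partial\db\psi$ is a complete K\"ahler metric on $\Omega$.
\end{enumerate}
\end{theorem}

The sets that occur form a class strictly between the closed complete pluripolar sets and the closed pluripolar sets. Indeed, the complement in $\C^2$ of a circle in $\C\times\{0\}$ violates (b), in agreement with \cite{DF}. On the other hand, Proposition \ref{prop:example} gives a smooth closed curve in $\C^2$ which has complete K\"ahler complement and is not complete pluripolar.

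\begin{remark}
The theorems also apply to a complete K\"ahler Riemann domain $\pi:\Omega\to\C^n$. Let $p\ne q$ lie over the same point $a$, and let $\chi$ be a cut-off function with small support, equal to $1$ near $p$. Solve $\db u=\db\chi$ with the weight $|\pi|^2+2n\log|\pi-a|$, using \cite[Th\'eor\`eme 5.1]{Demailly82}. Then $u(p)=u(q)=0$, so $\chi-u$ separates $p$ and $q$. Hence $\Omega$ is a domain in a Stein manifold, namely its envelope of holomorphy.
\end{remark}

Solvability of $\db$ in Euclidean $L^2$ spaces does not detect polar sets such as $\mathbb R^2\subset\C^2$, so the proof of Theorem \ref{thm:main} has to use the complete metric itself. On a two-dimensional slice we construct functions with compact support in $\Omega$ which approximate $1$ near a non-pseudoconvex boundary point, and which are holomorphic there up to an exponentially small error \emph{in the complete metric}. Their logarithms are almost subharmonic, and this bounds the mass of $\omega$.

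Section \ref{sect:prelim} collects the tools we need. Theorems \ref{thm:main}, \ref{thm:psh} and \ref{thm:char} are proved in Sections \ref{sect:main}, \ref{sect:psh} and \ref{sect:char}, and the last section ends with the example.

\section{Pluripolar sets and complete K\"ahler metrics}\label{sect:prelim}

We normalize $d^c$ so that $dd^c=\ii\partial\db$, and put $\beta=dd^c|z|^2$ on $\C^n$. A metric on an open set is called complete if it is complete on each component. If $\omega$ is a complete Hermitian metric on $\Omega$, there are functions $\chi_j\in C_c^\infty(\Omega,[0,1])$, equal to $1$ on any given compact set for large $j$, with
\begin{equation}\label{eq:cutoff}
d\chi_j\wedge d^c\chi_j\le\omega/j.
\end{equation}

By Josefson's theorem \cite{Josefson}, a pluripolar subset of $\C^n$ is contained in $\rho^{-1}(-\infty)$ for some psh function $\rho\not\equiv-\infty$ on $\C^n$. By Bedford--Taylor \cite{BT}, a Borel subset of a ball is pluripolar if it is a null set of $(dd^cu)^n$ for every bounded psh function $u$ on the ball. We shall also use the Chern--Levine--Nirenberg inequalities \cite[Chapter III, \S3]{Demaillybook} in the following form: if $\psi\not\equiv-\infty$ is a fixed psh function on a domain, then
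$$
(1+|\psi|)(dd^cu)^k\quad\text{and}\quad du\wedge d^cu\wedge(dd^cu)^k
$$
have locally bounded mass, uniformly over all smooth psh functions $u$ with $0\le u\le1$. Failure of pseudoconvexity will be detected by the next result.

\begin{theorem}[see {\cite[Theorem 4.1.25]{Hormander}}]\label{thm:quadric}
If an open set $G\subset\C^n$ is not pseudoconvex, there are a point $p\in\partial G$ and a real quadratic polynomial $q$ with $q(p)=0$ and $dq(p)\neq0$, such that $\{q<0\}\subset G$ near $p$ and the Levi form of $q$ is negative on some vector in $\ker\partial q(p)$.
\end{theorem}

Now let $\omega$ be a K\"ahler metric on an open set $\Omega\subset\C^2$, and let $\varphi\in C^\infty(\C^2)$ satisfy $dd^c\varphi\ge\beta$. We write
$$
\|a\|_\omega^2=\int_\Omega|a|_\omega^2\,e^{\varphi}\,dV_\omega,\qquad dV_\omega=\omega^2/2.
$$
Note the sign of the weight. The norm of a $(0,2)$-form does not depend on the metric, and for $(0,1)$-forms
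\begin{equation}\label{eq:product}
\langle a,b\rangle_\omega=\int_\Omega e^\varphi\,\ii\bar b\wedge a\wedge\omega .
\end{equation}
Every $1$-form $a$ satisfies $|a|^2_\omega\,dV_\omega\le|a|_\beta^2\,\beta\wedge\omega$, and also $\|a\|_\beta\le\|a\|_\omega$ if $\omega\ge\beta$. These two inequalities will be used without comment.

\begin{lemma}\label{lem:BKN}
\begin{enumerate}
\item[(i)] For every $U\in C_c^\infty(\Omega)$,
$$
\|\partial U+U\partial\varphi\|_\omega^2+\int_\Omega|U|^2e^\varphi\,\beta\wedge\omega\le\|\db U\|_\omega^2 .
$$
\item[(ii)] Assume that $\omega$ is complete. Let $g$ be a smooth $(0,1)$-form with $\|g\|_\omega$ and $\|\db g\|_\beta$ finite, and let $h$ be its projection onto the orthogonal complement of $\db C_c^\infty(\Omega)$ with respect to \eqref{eq:product}. Then $\|h\|_\beta\le\|\db g\|_\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the Bochner--Kodaira--Nakano identity \cite[Chapter VII, \S1]{Demaillybook} to the trivial line bundle with metric $e^\varphi$. Let $\lambda_1,\lambda_2$ be the eigenvalues of $dd^c\varphi$ with respect to $\omega$. On functions the curvature term is $(\lambda_1+\lambda_2)|U|^2dV_\omega=|U|^2dd^c\varphi\wedge\omega$, which gives (i). On a $(0,1)$-form $a$ it is
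$$
(\lambda_2|a_1|^2+\lambda_1|a_2|^2)\,dV_\omega=\ii\bar a\wedge a\wedge dd^c\varphi\ge\ii\bar a\wedge a\wedge\beta .
$$
Hence $\|a\|_\beta^2\le\|\db a\|_\omega^2+\|\db^*a\|_\omega^2$ for smooth $a$ with compact support. If $\omega$ is complete, the Andreotti--Vesentini density theorem \cite[Chapter VIII, Theorem 3.2]{Demaillybook} extends this to all $a$ such that $a$ and the distributions $\db a$, $\db^*a$ are square integrable. Since $\db h=\db g$ and $\db^*h=0$, we obtain (ii).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sect:main}

Until the final step, $\Omega$ is a bounded open subset of $\C^n$, $n\ge2$, and $\omega\ge\beta$ is a complete K\"ahler metric on $\Omega$. We extend $\omega$ by zero, so integrals involving $\omega$ are taken over $\Omega$ only. Let $G=G(\Omega,\omega)$ be the set of points of $\C^n$ having a neighborhood $V$ such that
$$
V\setminus\Omega\ \text{ has Lebesgue measure zero}\quad\text{and}\quad\int_V\omega\wedge\beta^{n-1}<\infty .
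$$
This is an open set containing $\Omega$. We shall prove that $\omega$ is closed on $G$, that $G\setminus\Omega$ is pluripolar, and that $G$ is pseudoconvex.

Given unitary coordinates $(z',t)\in\C^2\times\C^{n-2}$, a subscript $t$ denotes a slice. The restriction $\omega_t$ is a complete K\"ahler metric on $\Omega_t$. The first lemma is in the spirit of the $L^2$ approach to ends of complete K\"ahler manifolds; compare \cite{NR}.

\begin{lemma}\label{lem:closed}
The current $\omega$ is closed on $G$.
\end{lemma}

\begin{proof}
Suppose first that $n=2$. Let $\alpha$ be a test $1$-form on $G$, and let $\theta\in C_c^\infty(G)$ equal $1$ near $\supp\alpha$. Take $\varphi=|z|^2$. Then $\|\db\theta\|_\omega<\infty$, and Lemma \ref{lem:BKN}(ii) gives $U_j\in C_c^\infty(\Omega)$ with $\|\db U_j-\db\theta\|_\omega\to0$. As $G\setminus\Omega$ has measure zero, Lemma \ref{lem:BKN}(i) for $(\C^2,\beta)$ shows that $U_j\to\theta$ in $L^2(\C^2)$. The same inequality for $(\Omega,\omega)$ shows that $\{U_j\}$ is Cauchy in $L^2(\beta\wedge\omega)$ and that $\{dU_j\}$ is Cauchy for $\|\cdot\|_\omega$. The limits must be $\theta$ and $d\theta$. By Stokes' theorem on $\Omega$,
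$$
0=\int dU_j\wedge\alpha\wedge\omega+\int U_j\,d\alpha\wedge\omega\longrightarrow\int d\alpha\wedge\omega .
$$

Now let $n>2$. By Fubini's theorem, $G_t\subset G(\Omega_t,\omega_t)$ for almost every $t$. Therefore $\int d\alpha\wedge\omega\wedge\Xi=0$ for every test $1$-form $\alpha$ on $G$, where $\Xi=\bigwedge_k\ii dt_k\wedge d\bar t_k$. As the unitary coordinates vary, the forms $\Xi$ span all constant $(n-2,n-2)$-forms \cite[Chapter III, Lemma 1.4]{Demaillybook}. So the forms $\alpha\wedge\Xi$ span the test forms of bidegrees $(n-1,n-2)$ and $(n-2,n-1)$, and $d\omega=0$.
\end{proof}

The next lemma is essentially a case of Vigny's theorem \cite{Vigny} that sets of zero capacity for the Dinh--Sibony Sobolev space are pluripolar. We include a direct proof.

\begin{lemma}\label{lem:pluripolar}
The set $G\setminus\Omega$ is pluripolar.
\end{lemma}

\begin{proof}
Let $B\subset\subset G$ be a ball. By Lemma \ref{lem:closed}, $\omega=dd^c\psi$ on $B$ with $\psi$ psh. Put $f_j=1-\chi_j$, with $\chi_j$ as in \eqref{eq:cutoff}. For a psh function $u$ on $B$ with $0\le u\le1$, let $\mu_k=(dd^cu)^k\wedge\beta^{n-k}$. Fix a real function $\theta\in C_c^\infty(B)$ and $k<n$, and put $S=(dd^cu)^k\wedge\beta^{n-k-1}$.

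If $u$ is smooth, the Cauchy--Schwarz and Chern--Levine--Nirenberg inequalities give
\begin{align*}
\int\theta^2f_j^2\,d\mu_{k+1}
&=-2\int\theta f_j\,d(\theta f_j)\wedge d^cu\wedge S
\le C\Big(\int d(\theta f_j)\wedge d^c(\theta f_j)\wedge S\Big)^{1/2}\\
&\le C\Big(\int f_j^2|d\theta|_\beta^2\,d\mu_k+\frac1j\int\theta^2\,\omega\wedge S\Big)^{1/2},
\end{align*}
as well as $\int\theta^2\omega\wedge S=\int\psi\,dd^c(\theta^2)\wedge S\le C$. The constants are independent of $u$ and $j$. By mollification and the continuity of $\mu_k$ along decreasing sequences \cite{BT}, the inequality
$$
\int\theta^2f_j^2\,d\mu_{k+1}\le C\Big(\int f_j^2|d\theta|_\beta^2\,d\mu_k+\frac1j\Big)^{1/2}
$$
holds without the smoothness assumption. On $B$ the functions $f_j$ converge boundedly to the characteristic function of $B\setminus\Omega$. Hence $\mu_k(B\setminus\Omega)=0$ implies $\mu_{k+1}(B\setminus\Omega)=0$. Since $\mu_0(B\setminus\Omega)=0$, we get $\mu_n(B\setminus\Omega)=0$ for every $u$, and $B\setminus\Omega$ is pluripolar.
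\end{proof}

We come to the main step. Here nothing is known in advance about the mass of $\omega$ or the size of the complement of $\Omega$.

\begin{proposition}\label{prop:key}
Let $n=2$. Let $D\subset\C^2$ be a bounded open set, $L$ a compact neighborhood of $\partial D$, and $\Phi$ a smooth psh function on $\C^2$ such that
$$
\Phi\le0\ \text{ on }L,\qquad\Phi<-1\ \text{ on }L\setminus\Omega .
$$
Then $W:=D\cap\{\Phi>-1/5\}$ is contained in $G$.
\end{proposition}

\begin{proof}
Choose $F\in C_c^\infty(\C^2)$ with $F=1$ on $D$ and $\supp dF\subset L$. The set $L\cap\{\Phi\ge-1\}$ is a compact subset of $\Omega$. Let $\tau\in C_c^\infty(\Omega)$ equal $1$ near it, and put $g=\tau\,\db F$. We use the weights
$$
\varphi=N\Phi+|z|^2,\qquad N=1,2,\dots,
$$
and denote by $C$ constants independent of $N$. We have $e^\varphi\le C$ on $\supp g$, and $e^\varphi\le Ce^{-N}$ on the supports of $\db g$ and $\db F-g$.

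\smallskip
\emph{Step 1: approximation of $F$ by functions with compact support in $\Omega$.}
Let $h$ be the projection of $g$ as in Lemma \ref{lem:BKN}(ii), so that $\|h\|_\beta\le Ce^{-N/2}$. The coefficients of $\omega$ are bounded on the compact set $\supp g\subset\Omega$. By \eqref{eq:product}, the Euclidean estimate therefore improves to an estimate in the complete metric:
$$
\|h\|_\omega^2=\langle g,h\rangle_\omega\le C\|g\|_\beta\|h\|_\beta\le Ce^{-N/2}.
$$
As $\|h\|_\omega$ is the distance from $g$ to $\db C_c^\infty(\Omega)$, there is $U=U_N\in C_c^\infty(\Omega)$ with
\begin{equation}\label{eq:small}
\|\db U-g\|_\omega^2\le Ce^{-N/2}.
\end{equation}
Since $\|g\|_\omega\le C$, Lemma \ref{lem:BKN}(i) yields
\begin{equation}\label{eq:bounded}
\|\db U\|^2_\omega+\|\partial U+U\partial\varphi\|_\omega^2+\int|U|^2e^\varphi\,\beta\wedge\omega\le C.
\end{equation}
We also apply Lemma \ref{lem:BKN}(i) on $(\C^2,\beta)$ to $U-F$. Writing $\db(U-F)=(\db U-g)+(g-\db F)$, we get
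$$
\int_{\C^2}|U-F|^2e^\varphi\,\beta^2\le Ce^{-N/2}.
$$
On $W$ we have $F=1$ and $e^\varphi\ge e^{-N/5}$. Thus $\sum_N\int_W|U_N-1|^2\beta^2<\infty$, and
\begin{equation}\label{eq:ae}
U_N\to1\quad\text{almost everywhere on }W.
\end{equation}
In particular, $W\setminus\Omega$ has measure zero.

\smallskip
\emph{Step 2: the mass of $\omega$.}
Fix a smooth convex function $\kappa\ge0$ on $\mathbb R$ with zero set $(-\infty,-1/5]$ and with $\kappa'$ and $\kappa''$ bounded. Put
$$
s=\log|U|^2+\varphi,\qquad v=v_N=\kappa(s/N),
$$
where $v=0$ at the zeros of $U$. Then $v\in C_c^\infty(\Omega)$ and $0\le v\le C(1+|U|^2e^\varphi)$. We claim that
\begin{equation}\label{eq:claim}
\int v_N\,\beta\wedge\omega\le C.
\end{equation}

Choose $R$ with $\Omega\subset\{|z|<R\}$, and $\tau_1\in C_c^\infty(\Omega,[0,1])$ equal to $1$ near $\supp g$. The function $\zeta=(1-\tau_1)(R^2-|z|^2)$ is nonnegative on $\Omega$, and $dd^c\zeta=-\beta$ outside $\supp\tau_1$. By Stokes' theorem and \eqref{eq:bounded},
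\begin{equation}\label{eq:stokes}
\int v\,\beta\wedge\omega\le C\int_{\supp\tau_1}v\,\beta\wedge\omega-\int v\,dd^c\zeta\wedge\omega\le C-\int\zeta\,dd^cv\wedge\omega .
\end{equation}

On $\{U\ne0\}$ let $\sigma=\db U/U$ and $\xi=\ii(\sigma-\bar\sigma)$. The form $dd^c\log|U|^2=\ii(\partial\sigma-\db\bar\sigma)$ is the $(1,1)$-part of $d\xi$. Since $\varphi$ is psh and $\kappa$ is convex and nondecreasing,
$$
dd^cv\wedge\omega\ge N^{-1}\kappa'(s/N)\,d\xi\wedge\omega .
$$
The function $\eta=\zeta\,\kappa'(s/N)$ has compact support $A\subset\{U\ne0\}$, so
\begin{equation}\label{eq:error}
-\int\zeta\,dd^cv\wedge\omega\le-\frac1N\int\eta\,d\xi\wedge\omega=\frac1N\int d\eta\wedge\xi\wedge\omega .
\end{equation}
On $A$ we have
$$
g=0,\qquad 1\le e^{N/5}|U|^2e^\varphi,\qquad \partial s=\frac{\partial U+U\partial\varphi}{U}+\bar\sigma .
$$
Hence \eqref{eq:small} and \eqref{eq:bounded} give, respectively,
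\begin{gather*}
\int_A|\xi|_\omega^2\,dV_\omega\le Ce^{N/5}e^{-N/2},\\
\int_A|d\eta|_\omega^2\,dV_\omega\le C\int_A\big(\beta\wedge\omega+|\partial s|^2_\omega\,dV_\omega\big)\le Ce^{N/5}.
\end{gather*}
By the Cauchy--Schwarz inequality, the right side of \eqref{eq:error} is at most $Ce^{N/5-N/4}\le C$. Together with \eqref{eq:stokes}, this proves \eqref{eq:claim}.

By \eqref{eq:ae}, $v_N\to\kappa(\Phi)$ almost everywhere on $W$. Fatou's lemma gives $\int_W\kappa(\Phi)\,\beta\wedge\omega<\infty$. As $\kappa(\Phi)$ is continuous and positive on $W$, we conclude that $W\subset G$.
\end{proof}

For slicing we need a bound which is uniform in $(\Omega,\omega)$ and allows a pluripolar exceptional set. It follows from an integration by parts of the kind used in \cite{Sibony,FS}.

\begin{proposition}\label{prop:uniform}
Let $n=2$, let $D$ and $L$ be as in Proposition \ref{prop:key}, and let $\ell$ be a smooth psh function on $\C^2$ with $\ell\le0$ on $L$. Put
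$$
L'=L\cap\{\ell\ge-1\},\qquad D'=(D\setminus L)\cap\{\ell>-1/8\}.
$$
If $L'\setminus\Omega$ is pluripolar, then $D'\setminus\Omega$ has measure zero and
$$
\int_{D'}\beta\wedge\omega\le C_0\int_{L'}\beta\wedge\omega,
$$
where $C_0$ depends only on $D$ and $L$.
\end{proposition}

\begin{proof}
Let $\rho\not\equiv-\infty$ be psh on $\C^2$, negative on $L$, and equal to $-\infty$ on the compact set $L'\setminus\Omega$. For each $j$, a sufficiently fine mollification $\rho_j\ge\rho$ is negative on $L$ and less than $-j$ on $L'\setminus\Omega$. Proposition \ref{prop:key} applies to $\Phi_j=\ell+\rho_j/j$ and gives
$$
D\cap\{\Phi_j>-1/5\}\subset G.
$$
We have $\liminf_j\Phi_j\ge\ell$ wherever $\rho>-\infty$. So almost every point of $D'$ lies in $G$, and $D'\setminus\Omega$ has measure zero.

Fix a nonnegative $\zeta\in C_c^\infty(D)$ with $dd^c\zeta=-\beta$ on $D\setminus L$, and a constant $C_1>0$ with $dd^c\zeta\le C_1\beta$. Fix also a smooth convex function $\kappa\ge0$ with zero set $(-\infty,-1/6]$, and put $w_j=\kappa(\Phi_j)$. On $L$ the function $w_j$ is at most $\kappa(0)$, and it vanishes on $L\setminus L'$. The form $\zeta\,d^cw_j-w_j\,d^c\zeta$ has compact support in $G$. Thus Lemma \ref{lem:closed} gives
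$$
0\le\int\zeta\,dd^cw_j\wedge\omega=\int w_j\,dd^c\zeta\wedge\omega
\le-\int_{D'}w_j\,\beta\wedge\omega+C_1\kappa(0)\int_{L'}\beta\wedge\omega .
$$
Fatou's lemma yields the estimate, with $C_0=C_1\kappa(0)/\kappa(-1/8)$.
\end{proof}

\begin{proposition}\label{prop:pseudoconvex}
For every $n\ge2$, the set $G$ is pseudoconvex.
\end{proposition}

\begin{proof}
Suppose not, and take $p$ and $q$ from Theorem \ref{thm:quadric}. We may assume $p=0$. For a large constant $M$, the Levi form at $0$ of $r=-q+Mq^2$ is positive definite on some complex $2$-plane through $0$. Moreover $\{r>0\}\subset G$ near $0$.

Let $\Pi$ be any such plane, and choose unitary coordinates $(z',t)$ with $\Pi=\{t=0\}$. By Taylor's formula, $r(z',0)\ge\ell_0(z')+c|z'|^2$ near $0$, where $c>0$ and $\ell_0$ is a pluriharmonic polynomial with $\ell_0(0)=0$. Hence, for some $\varepsilon>0$,
\begin{equation}\label{eq:peak}
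|z'|\le\varepsilon,\quad(z',0)\notin G\quad\Longrightarrow\quad\ell_0(z')\le-c|z'|^2 .
\end{equation}
Put
$$
\ell=\frac{\ell_0}{c\varepsilon^2}-\frac1{10},\qquad D=\{|z'|<\varepsilon\}\cap\{\ell<-1/20\}.
$$
If $z'\in\partial D$ and $(z',0)\notin G$, then \eqref{eq:peak} gives $\ell(z')\le-1/10$. So $|z'|=\varepsilon$, and then $\ell(z')<-1$. We can therefore choose a compact neighborhood $L$ of $\partial D$ such that $0\notin L$, $\ell\le0$ on $L$, and $L'\times\{0\}\subset G$. Here $L'$ and $D'$ are as in Proposition \ref{prop:uniform}; note that $0\in D'$. Let $P\subset\C^{n-2}$ be a ball about $0$ with $L'\times\overline P\subset G$. (If $n=2$, the variable $t$ is absent.)

By Lemma \ref{lem:pluripolar}, the set $(L'\times P)\setminus\Omega$ is pluripolar. By the theorems of Josefson and Fubini, $L'\setminus\Omega_t$ is pluripolar in $\C^2$ for almost every $t\in P$. Apply Proposition \ref{prop:uniform} to $(\Omega_t,\omega_t)$ and integrate in $t$. We find that $(D'\times P)\setminus\Omega$ has measure zero and that
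$$
\int_{D'\times P}(\omega_{1\bar1}+\omega_{2\bar2})\,\beta^n\le C_0\int_{L'\times P}(\omega_{1\bar1}+\omega_{2\bar2})\,\beta^n<\infty .
$$
Thus $|e|^2_\omega$ is integrable near $0$ for each constant vector $e\in\Pi$. The admissible planes $\Pi$ form an open set, so their union contains a basis of $\C^n$. It follows that the trace of $\omega$ is integrable near $0$. Hence $0\in G$, which contradicts $0\in\partial G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let now $\Omega$ be a domain in a complex manifold $X$. If $\dim X=1$, then $\hO=\Omega$. Otherwise, define $G\subset X$ as above, using local coordinates. Let $B$ be a coordinate ball and $\omega_B\ge\beta$ a complete K\"ahler metric on $B$. Then $\omega+\omega_B$ is complete on $\Omega\cap B$, and
$$
G\cap B=G(\Omega\cap B,\,\omega+\omega_B).
$$
By Proposition \ref{prop:pseudoconvex}, $G$ is locally Stein, so $\hO\subset G$. Lemmas \ref{lem:closed} and \ref{lem:pluripolar} now give the theorem.
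\end{proof}

\begin{remark}\label{rem:forms}
If $\alpha$ is a smooth closed semipositive $(1,1)$-form on $\Omega$, then $\omega+\alpha$ is again a complete K\"ahler metric. Hence $\alpha$ also extends to a closed positive current on $\hO$.
\end{remark}

\section{Proof of Theorem \ref{thm:psh}}\label{sect:psh}

We follow the method of \cite{CWW,Wang22}, which rests on the following result.

\begin{theorem}[see {\cite[Theorem 1.3]{CWW}}]\label{thm:CWW}
Let $V\subset\C^n$ be a bounded complete K\"ahler domain and $u$ a psh function on $V$. For each $a\in V$ with $u(a)>-\infty$ there is a holomorphic function $f_a$ on $V$ such that $|f_a(a)|^2=e^{u(a)}$ and $\int_V|f_a|^2e^{-u}\beta^n\le C$, where $C$ depends only on $n$ and the diameter of $V$.
\end{theorem}

We also recall that a closed pluripolar set does not disconnect a domain, and that it is removable both for $L^2$ holomorphic functions and for psh functions locally bounded above; see \cite[Chapter I, \S5]{Demaillybook} and \cite[Section 2]{CWW}.

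\begin{proof}[Proof of Theorem \ref{thm:psh}]
We may assume that the dimension is at least two. Let $u$ be psh on $\Omega$, and let $W\supset\Omega$ be the open set of points of $\hO$ near which $u$ is bounded above. Since $\hO\setminus\Omega$ is pluripolar, an extension is unique, and it exists if $W=\hO$. By the minimality of $\hO$, it suffices to show that $W$ is locally Stein. For this we may replace $u$ by $\max\{u,0\}$.

Let $B$ be a coordinate ball. Let $H\subset P$ be the images of a standard Hartogs figure and of its polydisc under an injective holomorphic map of the polydisc into $\C^n$, and suppose $H\subset W\cap B$. We have to show that $P\subset W\cap B$. As $\hO\cap B$ is pseudoconvex, it contains $P$. So $V=P\cap\Omega$ is bounded and connected, and it is complete K\"ahler because $P$ and $\Omega$ are.

Take the functions $f_a$, $a\in V$, of Theorem \ref{thm:CWW}. Since $H\subset W$, they form a bounded family in $L^2_{\rm loc}(H)$. They thus extend to a locally bounded family of holomorphic functions on $H$, and then on $P$ by Hartogs' theorem. The extensions agree with the original functions on the connected set $V$. From $e^{u(a)}=|f_a(a)|^2$ we see that $u$ is bounded above near every point of $P$, as required.
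\end{proof}

\section{Proof of Theorem \ref{thm:char}}\label{sect:char}

The passage to bounded potentials below is taken from X.~Liu \cite{Liu}. The construction of a metric from (b) is a Hahn--Banach argument in the manner of Harvey--Lawson \cite{HL}.

\begin{proof}[Proof of Theorem \ref{thm:char}]
The implication (c)$\Rightarrow$(a) is trivial. Write $Y=\hO$, and let $\lambda\ge0$ be a smooth strictly psh exhaustion function of $Y$ such that $\omega_Y=dd^c\lambda$ is complete.

\smallskip
(a)$\Rightarrow$(b). Let $\omega$ be a complete K\"ahler metric on $\Omega$. By Theorem \ref{thm:main}, there is a locally finite covering of $Y$ by coordinate balls $B_k$ on which $\omega=dd^c\psi_k$, where $\psi_k<-e$ is psh on $B_k$ and smooth on $B_k\cap\Omega$. The function $v_k=1/\log|\psi_k|$ is psh with values in $[0,1]$. On $B_k\cap\Omega$ it satisfies
\begin{equation}\label{eq:bddpot}
dd^cv_k\ge\frac{\omega}{|\psi_k|\log^2|\psi_k|}+dw_k\wedge d^cw_k,\qquad w_k=\log\log|\psi_k| .
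\end{equation}
Choose real functions $\theta_k\in C_c^\infty(B_k)$ without common zeros, and consider the Hermitian metric
$$
\gamma=\omega_Y+\sum_k\theta_k^2\,dd^cv_k\quad\text{on }\Omega .
$$
A curve $[0,1)\to\Omega$ of finite $\gamma$-length converges in $Y$ to a point where some $\theta_k\neq0$. By \eqref{eq:bddpot}, $w_k$ is bounded on a tail of the curve, and hence so is $\psi_k$. By \eqref{eq:bddpot} again, this tail has finite $\omega$-length, so its limit lies in $\Omega$. Thus $\gamma$ is complete.

Let $T$ be a test current on $Y$. If $v$ is smooth and psh near $\supp\theta_k$ with $0\le v\le1$, completing the square gives
$$
dd^c(\theta_k^2e^v)\ge e^v\big(\theta_k^2\,dd^cv+dd^c(\theta_k^2)-4\,d\theta_k\wedge d^c\theta_k\big)\ge\theta_k^2\,dd^cv-C_k\,\omega_Y .
$$
Since $dd^cT$ has order zero, $\int\theta_k^2\,dd^cv\wedge T$ is bounded independently of $v$. Applying this to the mollifications of $v_k$ and using Fatou's lemma, we obtain $\int_\Omega\gamma\wedge T<\infty$. The cut-off functions \eqref{eq:cutoff} for $\gamma$ now show that $\Omega$ is $T$-parabolic.

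\smallskip
(b)$\Rightarrow$(c). Fix compact sets $Q\subset Y$ and $L\subset\Omega$, and $\varepsilon>0$. Call a pair $(u,\chi)$ admissible if $u\in C^\infty(Y,[-\varepsilon,\varepsilon])$, $\chi\in C_c^\infty(\Omega,[0,1])$ and $\chi=1$ on $L$. We claim that some admissible pair satisfies
\begin{equation}\label{eq:HB}
dd^cu>d\chi\wedge d^c\chi\quad\text{on }Q.
\end{equation}
Consider the continuous real $(1,1)$-forms along $Q$ which are bounded above by $dd^cu-d\chi\wedge d^c\chi$ for some admissible pair. They form a convex set. If the claim fails, this set misses the open cone of positive definite forms. The Hahn--Banach theorem then gives a nonzero positive current $T$ of bidimension $(1,1)$, supported in $Q$, such that
$$
\int dd^cu\wedge T\le\int d\chi\wedge d^c\chi\wedge T
$$
for all admissible pairs. Fixing $\chi$, we see that $T$ is a test current. By (b), the left side is then nonpositive for all smooth $u$ with $|u|\le\varepsilon$. This is false when $u$ is strictly psh near $Q$, and the claim follows.

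Let $\{L_j\}_{j\ge1}$ be increasing compact sets whose interiors exhaust $\Omega$. Apply \eqref{eq:HB} with $Q=\{\lambda\le j+1\}$, $L=L_j$ and $\varepsilon=4^{-j}$. Add to $u$ a rapidly increasing smooth convex function of $\lambda$ which vanishes on $\{\lambda\le j\}$. We get functions $u_j$ and $\chi_j$ with
$$
dd^cu_j\ge d\chi_j\wedge d^c\chi_j\ \text{ on }Y,\qquad|u_j|\le4^{-j}\ \text{ on }\{\lambda\le j\}.
$$
Then $u=\lambda+\sum_j2^ju_j$ is continuous and psh on $Y$, and $r=\sum_j(1-\chi_j)$ is a smooth exhaustion function of $\Omega$. By the Cauchy--Schwarz inequality, $dd^cu\ge\omega_Y+dr\wedge d^cr$ on $\Omega$. Richberg's theorem \cite[Chapter I, Theorem 5.21]{Demaillybook} gives a continuous psh function $\psi$ on $Y$, smooth on $\Omega$, with
$$
dd^c\psi\ge\tfrac12\,(\omega_Y+dr\wedge d^cr)\quad\text{on }\Omega .
$$
This metric is complete, because the exhaustion function $r$ has bounded gradient for it.
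\end{proof}

Finally, we show that ``pluripolar'' cannot be replaced by ``complete pluripolar'' in Theorem \ref{thm:main}. We use a lacunary series as in \cite{LMP}. We also use Col\c toiu's theorem \cite[Corollary 1]{Coltoiu}: a closed complete pluripolar subset of a Stein manifold is the $-\infty$ set of a global psh function which is smooth elsewhere.

\begin{proposition}\label{prop:example}
There is a smooth closed curve $\Gamma\subset\C^2$ which is not complete pluripolar and such that $\C^2\setminus\Gamma$ is complete K\"ahler.
\end{proposition}

\begin{proof}
Let $n_j=(j!)^4$ and $f(z)=\sum_{j\ge1}e^{-n_j/j}z^{n_j}$. This function is smooth on the closed unit disc. Let $K$ and $\Gamma$ be its graphs over the closed disc and the unit circle. Denote the partial sums by $f_j$, and put $m_j=n_{j+1}/(j+1)=(j+1)^3n_j$. Consider the series
$$
\sum_{j\ge1}\max\Big\{\frac1{m_j}\log\frac{|w-f_j(z)|}2,\,-1\Big\}.
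$$
On a compact set its $j$-th term is at most $C(j+1)^{-3}$. On $K$ all terms equal $-1$, because $|f-f_j|\le2e^{-m_j}$. At a point outside $K$, the numbers $|w-f_j(z)|$ tend to a positive limit if $|z|\le1$, and to infinity if $|z|>1$. So the sum is psh, and its $-\infty$ set is $K$. By Col\c toiu's theorem, $K=\rho^{-1}(-\infty)$ with $\rho$ psh on $\C^2$ and smooth outside $K$. By the same theorem and the maximum principle on the disc $K$, the curve $\Gamma$ is not complete pluripolar.

We verify (b) for $\Omega=\C^2\setminus\Gamma$. Let $T$ be a test current on $\C^2$ and $L\subset\Omega$ a compact set. Take a ball $B\supset K\cup L\cup\supp T$, and normalize $\rho\le0$ on $\overline B$. For each integer $N\ge1$ choose $A=A_N\ge N$ such that $|z|^{2N}<2$ on $\overline B\cap\{\rho\le-A/2\}$. Define on $B$
$$
v_N=\begin{cases}\max\{|z|^{2N},\,3+\rho/A\}&\text{where }\rho<-A/2,\\ 3+\rho/A&\text{where }\rho>-A.\end{cases}
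$$
This is a continuous psh function with $0\le v_N\le3$, and it equals $|z|^{2N}$ where $\rho<-3A$.

Fix smooth functions $a,b:[0,\infty)\to[0,1]$ such that $a=1$ near $0$, $a=0$ on $[e^{-4},\infty)$, $b=0$ on $[0,1/4]$, and $b=1$ on $[1/2,\infty)$. The functions $\eta_N=a(e^{\rho/A})\,b(|z|^{2N})$ are smooth on $B$ and equal $1$ near $\Gamma$. Their supports shrink to $\Gamma$ as $N\to\infty$, and
$$
d\eta_N\wedge d^c\eta_N\le C\,dd^c\big(v_N^2+e^{2\rho/A}\big)
$$
as currents, with $C$ independent of $N$. The potentials on the right are uniformly bounded. Mollifying this inequality, we get $\int d\eta_N\wedge d^c\eta_N\wedge T\le C_T$ for all $N$.

Choose $N_1<\dots<N_m$ so that $\eta_{N_1}=0$ on $L$ and $\eta_{N_k}=1$ near $\supp\eta_{N_{k+1}}$. Let $\theta\in C_c^\infty(B,[0,1])$ equal $1$ near $L\cup\supp T$, and put $\chi=\theta\,(1-m^{-1}\sum_k\eta_{N_k})$. Then $\chi\in C_c^\infty(\Omega,[0,1])$ and $\chi=1$ on $L$. The forms $d\eta_{N_k}$ have disjoint supports, so $\int d\chi\wedge d^c\chi\wedge T\le C_T/m$. Hence $\Omega$ is $T$-parabolic, and Theorem \ref{thm:char} applies.
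\end{proof}

\begin{remark}
Integration over the disc $K\setminus\Gamma$ defines a closed positive $(1,1)$-current on $\C^2\setminus\Gamma$. It has no closed positive extension to $\C^2$, since such an extension would be nonzero with compact support. So the forms in Remark \ref{rem:forms} cannot be replaced by arbitrary closed positive currents.
\end{remark}

\end{document}
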